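\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\bbS{{\mathbb S}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\rd{{\mathrm d}}
\def\re{{\mathrm e}}
\def\ri{{\mathrm i}}
\def\sw{{\mathsf s}}
\def\fl{{\mathsf f}}
\def\eps{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ch}{\operatorname{Ch}}
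\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}

\title[Gap labels and edge states in interacting chains]{Gap labelling and edge states for dislocations in interacting quantum chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-dimensional quantum lattice systems with finite range interactions of arbitrary strength. We prove that the number of ground states with a given spectral gap is bounded by a constant. In particular, every gapped ground state of a translation invariant chain is periodic. We deduce a gap labelling theorem for interacting particles, in which the one-body labels are divided by an integer. For a dislocation in a quasi-periodic chain, we prove that the label, the Chern number and the spectral flows of the edge addition energies are the same rational number. The existence of one gapped ground state suffices: we make no assumption of uniqueness, finite degeneracy or covariance.
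\end{abstract}

\maketitle

\section{Introduction}

For independent electrons on a line, a spectral gap carries an integer which can be read in three ways. It determines the density of electrons below the gap, it is a Chern number, and it counts the edge states that cross the gap when a dislocation is opened through one period. Gontier~\cite{Gon20} and Drouot~\cite{Dro21} proved this for periodic media, and related results for aperiodic media are in~\cite{JM82,Bel92,KZ05}. The one-body theory of edge states has since reached general boundary conditions, incommensurate edges and mobility gaps~\cite{Bal26,AW26,BY26}.

Interactions create a new difficulty. The ground state can break the symmetries of the Hamiltonian, and the indices can be fractional. It is not even clear that they are rational, since the particles might form a quasicrystal unrelated to the underlying medium. We prove that a spectral gap forbids this, and we obtain gap labelling and bulk-edge correspondence for interacting chains.

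\subsection*{Main results in the bulk}

We put a copy of $\C^d$ on each site of $\Z$. We write $\cA$ for the quasi-local algebra, and $\cA_\Lambda$ for the observables supported in $\Lambda\subset\Z$. An {\em interaction} is a sequence $h=(h_x)_{x\in\Z}$ with
\[
h_x=h_x^*\in\cA_{[x,x+r]},\qquad \|h_x\|\le J,
\]
where $r\ge1$ and $J$ are fixed. For a local observable $A$ we set $[H,A]:=\sum_x[h_x,A]$. Given $\gamma>0$, a state $\omega$ is a {\em $\gamma$-gapped ground state} of $h$ if
\begin{equation}\label{eq:gap}
\omega\left(A^*[H,A]\right)\ge\gamma\left(\omega(A^*A)-|\omega(A)|^2\right)\quad\text{for all local }A.
\end{equation}
This is the standard notion in infinite volume, also called a locally unique gapped ground state~\cite{Tas22}. It says that local excitations of $\omega$ cost an energy at least $\gamma$, and it says nothing about the other ground states.

\begin{theorem}[Finiteness]\label{th:finite}
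There is an integer $N=N(d,r,J/\gamma)$ such that every interaction has at most $N$ $\gamma$-gapped ground states. In particular, if $h$ is translation invariant, each of them is periodic, with period at most $N$.
\end{theorem}

The Lieb--Schultz--Mattis argument~\cite{LSM61,OYA97,Tas22} shows that, when the charge is conserved, a gapped ground state of period $q$ has its density in $\frac1q\Z$. The commensurability principle~\cite{OYA97,Osh00} states that a gap is possible only at rational density. The argument does not give this, because it presupposes a period. Theorem~\ref{th:finite} supplies the period, and so proves the principle in dimension one. It is a quantum counterpart of the theorem of Radin and Schulman on classical chains~\cite{RS83}. It is false in dimension two, where a stack of decoupled Ising chains has uncountably many gapped ground states.

\medskip

We now turn to aperiodic media. Let $\tau$ be the automorphism of $\cA$ which moves each site one step to the right. Let $T$ be a minimal homeomorphism of a compact metric space $\Theta$. A {\em covariant family} is a family of interactions of the form
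\[
h^\theta_x=\tau^x\big(h_0^{T^x\theta}\big),\qquad\text{with }\theta\mapsto h_0^\theta\text{ continuous}.
\]
We write $S\omega:=\omega\circ\tau$, and we let $S$ act on tuples by $S(\theta,\omega,\dots):=(T\theta,S\omega,\dots)$. States carry the weak-$*$ topology. The family is {\em quasi-periodic} if $\Theta=\TT^\nu=\R^\nu/\Z^\nu$ and $T\theta=\theta+\alpha$, with $1,\alpha_1,\dots,\alpha_\nu$ rationally independent.

The charge at $x$ is $n_x:=\tau^x(n_0)$, where $n_0\in\cA_{\{0\}}$ is self-adjoint with integer eigenvalues. An interaction {\em conserves the charge} if each $h_x$ commutes with $n_x+\dots+n_{x+r}$. For a $T$-invariant probability measure $\PP$, we set
\[
\mathfrak S:=\Big\{\int f\,\rd\PP\ :\ f\in C(\Theta,\R),\ \ \re^{2\ri\pi f}=\frac{u\circ T}{u}\ \text{ for some }u\in C(\Theta,\bbS^1)\Big\}.
\]
For ergodic $\PP$ this is the Schwartzman group, which contains the gap labels of independent electrons~\cite{JM82,Bel92,DF23}.

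\begin{theorem}[Gap labelling with interactions]\label{th:label}
Let $(h^\theta)$ be a covariant family. Assume that, for one value of $\theta$, the interaction $h^\theta$ has a $\gamma$-gapped ground state $\omega$. Then the orbit closure $\cG$ of $(\theta,\omega)$ is minimal, and is a covering of $\Theta$ with $q\le N$ sheets. If the charge is conserved, the mean density over the sheets satisfies
\[
\rho:=\frac1q\int_\Theta\ \sum_{\omega':\,(\theta',\omega')\in\cG}\omega'(n_0)\ \rd\PP(\theta')\quad\in\ \frac1q\,\mathfrak S .
\]
If in addition the family is quasi-periodic, there are $m_0\in\Z$ and $m\in\Z^\nu$ such that
\begin{equation}\label{eq:label}
\boxed{\lim_{L\to\infty}\frac1L\sum_{x=1}^L\omega(n_x)=\rho=\frac{m_0+m\cdot\alpha}{q}.}
\end{equation}
\end{theorem}

The persistence of one-body gaps under weak interactions was studied in~\cite{Mas16} for the Aubry--Andr\'e model, and fractional states were found numerically in~\cite{XLC13}. Every denominator $q$ occurs, see Section~\ref{ssec:example}.

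\subsection*{Main results for dislocations}

Let $(h^\theta)$ be quasi-periodic and conserve the charge, and let $\theta$, $\omega$, $\cG$, $q$ be as above. Fix $e\in\Z^\nu$. The path $t\mapsto\theta-te$ is the lattice version of the translation $V(x-t)$ in~\cite{Gon20}. It has a unique lift $(\theta-te,\omega_t)\in\cG$ with $\omega_0=\omega$, and we will see that $\omega_{t+q}=\omega_t$.

On the left we place a fixed charge conserving interaction $h^-$, in a state $\omega^-$. A {\em junction} is a continuous $1$-periodic family of charge conserving interactions $h^{\sharp,t}$ such that, for some $\ell\ge0$,
\[
h^{\sharp,t}_x=h^-_x\quad\text{for }x<-\ell,\qquad h^{\sharp,t}_x=h^{\theta-te}_x\quad\text{for }x>\ell.
\]
The two main examples are:
\begin{itemize}
\item the domain wall $h_x^{\sharp,t}=\chi(x)h_x^\theta+(1-\chi(x))h_x^{\theta-te}$, with $\chi$ a switch function and $\omega^-=\omega$;
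\item the Dirichlet edge, where $h^{\sharp,t}_x=h_x^{\theta-te}$ for $x\ge1$, and where each site $x\le0$ is frozen in an eigenvector of $n_x$ by a large on-site term.
\end{itemize}
We say that a bounded open interval $g$ is an {\em open gap} if, for each chemical potential $\mu\in g$, the states $\omega$ and $\omega^-$ are gapped ground states of $(h_x^\theta-\mu n_x)$ and $(h_x^--\mu n_x)$ respectively. The size of the gap may depend on $\mu$. We consider the following indices.

\medskip

\noindent\underline{\bf Bulk index}. It is $\cB:=m\cdot e/q$, and it is determined by the density~\eqref{eq:label}.

\medskip

\noindent\underline{\bf Chern number}. In Section~\ref{ssec:pol} we attach a polarisation $P(\omega)\in\bbS^1$ to each gapped ground state. We write $P(\omega_t)=\re^{2\ri\pi p(t)}$ with $p$ continuous, and we set $\Ch:=(p(0)-p(q))/q$. This is the many-body Chern number of Niu and Thouless~\cite{NT84}, in its polarisation form.

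\medskip

\noindent\underline{\bf Spectral flow}. Write $h^+:=h^{\theta-te}$ and $\omega^+:=\omega_t$. A state $\varphi$ is {\em admissible} if it equals $\omega^-$ on some left half-line and $\omega^+$ on some right half-line. The grand potential of the junction is
\begin{equation}\label{eq:G}
G(t,\mu):=\inf_{\varphi\text{ admissible}}\cE^{t,\mu}(\varphi),\qquad
\cE^{t,\mu}(\varphi):=\sum_{x\in\Z}\left[\varphi(h_x^{\sharp,t}-\mu n_x)-\omega^\pm(h_x^\pm-\mu n_x)\right],
\end{equation}
with the sign $-$ for $x\le0$ and $+$ for $x>0$. The {\em edge charge} $Q(t,\mu)$ is the right derivative of $-G$ in $\mu$. Its jumps are the {\em edge levels}. They are the energies at which the junction binds more particles, and they play the role of the one-body edge eigenvalues. The spectral flow $\cS^\sharp$ is $1/q$ times the net number of levels which cross a given energy downwards as $t$ goes from $0$ to $q$.

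\begin{theorem}[Bulk-edge correspondence]\label{th:bec}
Let $g$ be an open gap. The edge charge is piecewise constant in $\mu\in g$, with integer jumps. Counted with these multiplicities, the edge levels are the values in $g$ of continuous functions $\dots\le\lambda_k(t)\le\lambda_{k+1}(t)\le\cdots$ from $\R$ to $\overline g$, which satisfy $\lambda_k(t+q)=\lambda_{k-m\cdot e}(t)$. Moreover,
\[
\boxed{\cB=\Ch=\cS^\sharp=\frac{m\cdot e}{q}.}
\]
The flow is therefore the same for all junctions and all energies in $g$. If $m\cdot e\ne0$, each energy in $g$ is an edge level for some $t$.
\end{theorem}

Earlier many-body index theorems assume the structure that Theorem~\ref{th:label} provides. Integer quantisation of the pumped charge is known for loops of invertible states~\cite{KS20,BDFJ24}. Rational quantisation is known when the ground space has a fixed finite dimension~\cite{BBDF21}. On the edge side, gapless excitations are obtained in~\cite{Tas23} from a $\Z_2$ index, and bulk-edge correspondence is proved in~\cite{MP22} for weakly interacting Hall systems. To our knowledge the three theorems above are new.

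\medskip

The idea behind Theorem~\ref{th:finite} is the following. If two gapped ground states look alike in two windows, one can exchange them between the windows at a small total cost, whatever the distance between the windows. The gap then forces them to be close in between. This is a quantum form of the crossing argument of Aubry--Mather theory~\cite{ALD83}. Its main input is Hastings' entanglement bound~\cite{Has07}, whose link with the split property is due to Matsui~\cite{Mat13}.

\begin{remark}[Scope]
The results also apply to lattice fermions (Appendix~\ref{app:fermions}). We do not treat particles in the continuum, nor phases with a charge gap but gapless neutral excitations. The constant $N$ comes from a compactness argument and is not explicit.
\end{remark}

Section~\ref{sec:facts} collects basic facts and states three gluing lemmas. Theorems~\ref{th:finite} and~\ref{th:label} are proved in Section~\ref{sec:bulk}, and Theorem~\ref{th:bec} in Section~\ref{sec:edge}. The gluing lemmas are proved in Section~\ref{sec:proofs}. Appendix~\ref{app:Hastings} contains a proof of the version of Hastings' bound that we use.

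\section{First facts and notation}\label{sec:facts}

\subsection{Gapped ground states}

Intervals are intervals of integers. We write $H_{a,b}:=\sum_{a<z\le b}h_z$, and $\|\varphi\|_\Lambda$ for the norm of the restriction of a functional $\varphi$ to $\cA_\Lambda$. Two states are {\em $\delta$-close on $\Lambda$} if $\|\varphi-\varphi'\|_\Lambda\le\delta$.

Let $\cX$ be the set of pairs $(h,\omega)$ satisfying~\eqref{eq:gap}, for fixed $d,r,J,\gamma$. Interactions carry the product topology. Since~\eqref{eq:gap} is a closed condition, $\cX$ is compact. It is also invariant under translations.

Let $(h,\omega)\in\cX$, let $(\cH,\Omega)$ be the GNS representation of $\omega$, and identify $\cA$ with its image. We recall from~\cite[Sections 5.3.3 and 6.2]{BR97} that $\omega([H,A])=0$, and that the local observables form a core for the generator of the dynamics. The dynamics is implemented by a self-adjoint operator $H$ with $H\Omega=0$ and $\re^{\ri sH}\in\cA''$. Condition~\eqref{eq:gap} means that $H\ge\gamma(1-|\Omega\ket\bra\Omega|)$.

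\begin{lemma}\label{lem:basic}
Let $(h,\omega)\in\cX$.
\begin{enumerate}
\item[(i)] The state $\omega$ is pure. If $(h,\omega')\in\cX$ and $\omega'\ne\omega$, then $\|\omega-\omega'\|=2$.
\item[(ii)] Let $\psi=\sum_i\omega(K_i^*\cdot K_i)$, with finitely many local $K_i$ such that $\sum K_i^*K_i=1$. Then $\sum_z(\psi-\omega)(h_z)\ge\frac\gamma4\|\psi-\omega\|^2$.
\item[(iii)] For every state $\varphi$ and all $a<b$, we have $(\varphi-\omega)(H_{a,b})\ge-4rJ$.
\item[(iv)] If a state $\varphi$ satisfies $\varphi\le C\omega$ on a right half-line, then $\|\varphi-\omega\|_{[b,\infty)}\to0$ as $b\to\infty$. The same holds on the left.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The algebra $\cA''$ contains the projector on the cyclic vector $\Omega$, so the representation is irreducible. Suppose that $\omega'$ has an equivalent representation. The two Hamiltonians then differ by a constant, which vanishes because both spectra start at $0$. The kernel of $H$ has dimension one, so $\omega'=\omega$. Inequivalent pure states are at distance $2$.

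(ii) The sum equals $\sum_i\omega(K_i^*[H,K_i])$, which is at least $\gamma(1-\sum_i|\omega(K_i)|^2)$. If $\varrho$ is the density matrix of $\psi$, then $\sum_i|\omega(K_i)|^2=\bra\Omega,\varrho\Omega\ket\le1-\frac14\|\psi-\omega\|^2$.

(iii) Apply (ii) to the product of $\varphi$ on $(a,b]$ and $\omega$ on the complement. At most $2r$ terms straddle the two cuts.

(iv) By the Riesz theorem, $\varphi(A)=\bra\xi,A\Omega\ket$ on the half-line, for some $\xi\in\cH$. If $A_b\in\cA_{[b,\infty)}$ is a bounded sequence, its weak limit points commute with $\cA$, hence are scalars. So $\bra\xi,A_b\Omega\ket-\bra\xi,\Omega\ket\omega(A_b)\to0$, and $\bra\xi,\Omega\ket=1$.
\end{proof}

We also use the Gottschalk--Hedlund theorem~\cite{GH55}: on a compact minimal system, a continuous function with bounded Birkhoff sums has the form $v\circ S-v$ with $v$ continuous.

\subsection{The polarisation}\label{ssec:pol}

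The polarisation is the charge of a half-line, modulo $1$. The construction is known~\cite{Res98,AGL01,Tas22}, and we recall it because we need its continuity.

Let $f_L$ equal $1$ on $[-L,L]$, vanish for $|x|\ge2L$, and be affine in between. The $n_x$ commute, so we may regard them as random variables with law given by $\omega$. We set
\[
X_L^+:=\sum_{x>0}f_L(x)\,(n_x-\omega(n_x)),\qquad X_L^-:=\sum_{x\le0}f_L(x)\,(n_x-\omega(n_x)).
\]

\begin{lemma}\label{lem:pol}
Let $(h,\omega)\in\cX$, where $h$ conserves the charge. Then $\omega$ is gauge invariant, and $X_L^\pm$ converge in $L^2$ to opposite limits $\pm X$. The variable $\re^{2\ri\pi X}$ is almost surely equal to a constant $P(\omega)$. The function $P$ is continuous on the set of such pairs, and
\begin{equation}\label{eq:cocycle}
P(S\omega)=P(\omega)\,\re^{2\ri\pi\omega(n_1)}.
\end{equation}
\end{lemma}

\begin{proof}
For finitely supported $f$, let $A=\sum f(x)n_x$. By charge conservation, $[A,[h_x,A]]$ does not change if we add a constant to $f$ on $[x,x+r]$. Hence~\eqref{eq:gap} gives
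\begin{equation}\label{eq:var}
\gamma\operatorname{Var}(A)\le\omega(A[H,A])=\tfrac12\omega([A,[H,A]])\le C\sum_x|f(x+1)-f(x)|^2.
\end{equation}
Therefore $X_L^++X_L^-$ has $L^2$ norm at most $CL^{-1/2}$, and so has $X_L^\pm-X_{L'}^\pm$ for $L'>L$. This proves the convergence. It also shows that $\omega([X_L^++X_L^-,B])\to0$ for local $B$, which is gauge invariance.

Let $V=\re^{2\ri\pi X_L^+}$. The unit jump of the profile at the origin has no effect on $V^*h_xV$, since the charges are integers. A second order expansion gives
\begin{equation}\label{eq:twist}
\left\|V^*[H,V]+V[H,V^*]\right\|\le C/L .
\end{equation}
By~\eqref{eq:gap}, $|\omega(V)|\to1$, so $\re^{2\ri\pi X}$ is constant. Since $|P(\omega)-\omega(V)|\le CL^{-1/2}$, the function $P$ is a uniform limit of continuous functions. Finally, moving the cut one step to the right replaces $X$ by $X-n_1+\omega(n_1)$, because the change of profile is negligible by~\eqref{eq:var}. This gives~\eqref{eq:cocycle}.
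\end{proof}

\subsection{Gluing two states}

Given $\eps>0$, there are $R\ge r$ and $\delta>0$, depending only on $\eps,d,r,J,\gamma$, for which the next two lemmas hold. We write $W_x:=[x-R,x+R]$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $(h,\omega)\in\cX$, and let $\varphi,\varphi'$ be any two states which are $\delta$-close to $\omega$ on $W_x$. There is a state $\psi$, equal to $\varphi$ on $(-\infty,x-R+r)$ and to $\varphi'$ on $(x+R-r,\infty)$, such that
\[
\sum_{z\le x}(\psi-\varphi)(h_z)+\sum_{z>x}(\psi-\varphi')(h_z)\le\eps .
\]
Only the terms supported in $W_x$ contribute to these sums.
\end{lemma}

\begin{lemma}[Insertion]\label{lem:insert}
Let $(h,\omega)\in\cX$, and let $\varphi$ be any state which is $\delta$-close to $\omega$ on $W_x$ and on $W_y$, with $y-x>2R$. Then
\[
\frac\gamma4\|\varphi-\omega\|^2_{(x+R,\,y-R)}\le(\varphi-\omega)(H_{x,y})+2\eps .
\]
\end{lemma}

The error does not depend on $y-x$. This is the key point of the article.

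The third lemma needs no gap, and is used only in Section~\ref{ssec:cont}. For a state $\sigma$ and a finite set $\Lambda$, let $\Ent(\Lambda)$ be the von Neumann entropy of $\sigma$ on $\Lambda$. For disjoint finite sets, the mutual information and its conditional version are
\begin{align*}
I_\sigma(\Lambda:\Lambda')&:=\Ent(\Lambda)+\Ent(\Lambda')-\Ent(\Lambda\cup\Lambda'),\\
I_\sigma(\Lambda:\Lambda'\,|\,\Lambda'')&:=I_\sigma(\Lambda:\Lambda'\cup\Lambda'')-I_\sigma(\Lambda:\Lambda'').
\end{align*}
Both are symmetric in $\Lambda,\Lambda'$. The first is nondecreasing in $\Lambda'$ and at most $2|\Lambda|\log d$. Hence, for fixed $\sigma$ and fixed finite $\Lambda\subset(-\infty,x]$,
\begin{equation}\label{eq:CMI}
\sup_{z>y}\ I_\sigma\big(\Lambda:(y,z]\ \big|\ (x,y]\big)\xrightarrow[y\to\infty]{}0 .
\end{equation}

\begin{lemma}[Gluing without a gap]\label{lem:markov}
Let $\Lambda_1,\Lambda_2,\Lambda_3\subset\Z$ be disjoint, with $\Lambda_2$ finite, and let $\Lambda_0\subset\Lambda_1$ be finite. Let $0<\eps\le1$. Assume that $\varphi$ and $\sigma$ are $\eps^2$-close on $\Lambda_0\cup\Lambda_2$, and that $I_\sigma(\Lambda_0:\Lambda\,|\,\Lambda_2)\le\eps^2$ for all finite $\Lambda\subset\Lambda_3$. Then there is a state equal to $\varphi$ on $\Lambda_1$, equal to $\sigma$ on $\Lambda_2\cup\Lambda_3$, and $7\eps$-close to $\sigma$ on $\Lambda_0\cup\Lambda_2$.
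\end{lemma}

\section{Gapped ground states in the bulk}\label{sec:bulk}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Take $\eps=\gamma/4$, and the corresponding $R$ and $\delta$. Suppose that two $\gamma$-gapped ground states $\omega,\omega'$ of $h$ are $\delta$-close on $W_{-L}$ and on $W_L$, with $L>R$. We apply Lemma~\ref{lem:insert} twice, exchanging the roles of $\omega$ and $\omega'$, and add the inequalities. The energies cancel, and we get
\begin{equation}\label{eq:cross}
\|\omega-\omega'\|^2_{(-L+R,\,L-R)}\le 8\eps/\gamma=2 .
\end{equation}
Partition the state space of $\cA_{W_0}$ into $M$ sets of diameter at most $\delta$, and let $N:=M^2$. Assume that $h$ has $N+1$ distinct $\gamma$-gapped ground states. By Lemma~\ref{lem:basic}(i), for large $L$ their mutual distances on $(-L+R,L-R)$ all exceed $\sqrt2$. By the pigeonhole principle, two of them are $\delta$-close on both $W_{-L}$ and $W_L$. This contradicts~\eqref{eq:cross}. By scaling, $N$ depends on $J$ and $\gamma$ only through $J/\gamma$.

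If $h$ is translation invariant, $S$ permutes the $\gamma$-gapped ground states, and the last assertion follows.
\end{proof}

\subsection{The covering property}

Let $(h^\theta)$ be a covariant family, and let $F(\theta)$ be the finite set of $\gamma$-gapped ground states of $h^\theta$. The graph of $F$ is compact and $S$-invariant. By minimality of $T$, if one fibre is nonempty then all are, and we assume this. Finiteness alone would still allow $F$ to jump, and the jumps would produce new labels. We exclude them by showing that a gapped ground state cannot contain a domain wall, since the wall could be moved far away at almost no cost.

\begin{proposition}\label{prop:cover}
The graph of $F$ is a covering of $\Theta$ with a constant number of sheets. It is a finite disjoint union of minimal sets.
\end{proposition}

\begin{proof}
The map $F$ is upper semicontinuous, so it has a point of continuity $\theta_*$ for the Hausdorff distance~\cite{For51}. Write $F(\theta_*)=\{\sigma_1,\dots,\sigma_M\}$, and let $Z$ be the orbit closure of $\zeta_*:=(\theta_*,\sigma_1,\dots,\sigma_M)$. It projects onto $\Theta$.

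\medskip

\noindent{\em Step 1: $Z$ is minimal.} Each point in the orbit of $\zeta_*$ lists a whole fibre of $F$. By continuity at $\theta_*$, the points of $Z$ above $\theta_*$ are therefore obtained from $\zeta_*$ by permuting the states. A minimal subset of $Z$ contains one of these points, and permutations commute with $S$. So $\zeta_*$ lies in a minimal set, which is then $Z$. The equality of two coordinates is a closed invariant condition, so the $M$ states of any point of $Z$ are distinct.

\medskip

\noindent{\em Step 2: if $\zeta=(\theta,\omega_1,\dots,\omega_M)\in Z$, then $F(\theta)=\{\omega_1,\dots,\omega_M\}$.} Let $\omega\in F(\theta)$. Choose $y_k\to+\infty$ with $T^{y_k}\theta\to\theta_*$. Along a subsequence, $S^{y_k}\zeta$ tends to a permutation of $\zeta_*$, and $S^{y_k}\omega$ tends to an element of $F(\theta_*)$. Hence $S^{y_k}(\omega-\omega_j)\to0$ for some $j$. In the same way, $S^{x_k}(\omega-\omega_i)\to0$ for some $i$ and some $x_k\to-\infty$. We prove that $\omega=\omega_i$. All energies refer to $h^\theta$.

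Fix $\eps>0$, and the corresponding $R,\delta$. Let $x=x_k$ and $y=y_k$, with $k$ so large that $y-x>2R$ and that $\omega$ is $\delta/2$-close to $\omega_i$ on $W_x$ and to $\omega_j$ on $W_y$. By Step 1, we can let $L\to+\infty$ along a sequence with $S^L\zeta\to\zeta$. Let $\omega':=S^{-L}\omega$, which is $\omega$ moved by $L$ sites to the right. For large $L$, it is $\delta$-close to $\omega_i$ on $W_{x+L}$ and to $\omega_j$ on $W_{y+L}$.

Using Lemma~\ref{lem:glue}, we glue $\omega_i$ to $\omega'$ at $x+L$, and then we glue the result to $\omega_j$ at $y+L$. We obtain a state $\varphi$ equal to $\omega_i$ on $(-\infty,x+L-R)$ and to $\omega_j$ on $(y+L+R,\infty)$. Choose $y'>y+L+2R$ in the sequence $(y_k)$, such that $\omega$ is $\delta$-close to $\omega_j$ on $W_{y'}$. Then
\[
\varphi(H_{x,y'})\le\omega_i(H_{x,x+L})+\omega'(H_{x+L,y+L})+\omega_j(H_{y+L,y'})+2\eps .
\]
Lemma~\ref{lem:insert}, applied to the ground state $\omega_j$, gives $\omega(H_{y,y'})\ge\omega_j(H_{y,y'})-2\eps$. Therefore
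\[
(\varphi-\omega)(H_{x,y'})\le(\omega_i-\omega_j)(H_{x,x+L})+\Big[(\omega'-\omega_j)(H_{x+L,y+L})-(\omega-\omega_j)(H_{x,y})\Big]+4\eps .
\]
The bracket tends to $0$, because $T^L\theta\to\theta$ and $S^L\omega_j\to\omega_j$. The first term is a Birkhoff sum of the continuous function $(\omega_i-\omega_j)(h_1^\theta)$ on $Z$, and these sums are bounded by Lemma~\ref{lem:basic}(iii). By the Gottschalk--Hedlund theorem it equals $v(S^{x+L}\zeta)-v(S^x\zeta)$ with $v$ continuous, so it also tends to $0$.

Now $\varphi$ is $\delta$-close to $\omega$ on $W_x$ and on $W_{y'}$. Lemma~\ref{lem:insert}, applied to the ground state $\omega$, gives
\[
\frac\gamma4\|\omega_i-\omega\|^2_{(x+R,\,x+L-R)}\le6\eps+o(1).
\]
We let $L\to\infty$, then $k\to\infty$, then $\eps\to0$, and we find $\omega=\omega_i$.

\medskip

\noindent{\em Step 3: conclusion.} Every point of the compact set $Z$ lists its fibre without repetition. So $F$ is continuous with constant cardinality $M$, and its graph is a covering. The graph is the union of the $M$ coordinate images of $Z$. These are minimal, hence pairwise equal or disjoint.
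\end{proof}

\subsection{The gap labels and the Chern number}

\begin{proof}[Proof of Theorem~\ref{th:label}]
By Proposition~\ref{prop:cover}, $\cG$ is minimal, and is open and closed in the graph of $F$. The cardinality of its fibre $\cG_\theta$ is locally constant and $T$-invariant, hence equal to a constant $q\le N$. The functions
\[
u(\theta):=\prod_{\omega'\in\cG_\theta}P(\omega')\qquad\text{and}\qquad f(\theta):=\sum_{\omega'\in\cG_\theta}\omega'(n_1)
\]
are continuous, and $u\circ T=\re^{2\ri\pi f}u$ by~\eqref{eq:cocycle}. So $q\rho=\int f\,\rd\PP\in\mathfrak S$.

On the torus, write $u(\theta)=\re^{2\ri\pi(m\cdot\theta+w(\theta))}$, with $m\in\Z^\nu$ and $w\in C(\TT^\nu,\R)$. Then $f=m_0+m\cdot\alpha+w\circ T-w$ for some integer $m_0$, so $q\rho=m_0+m\cdot\alpha$. Finally, $S$ is an isometry of $\cG$ for the lifted flat metric. A minimal isometry is uniquely ergodic, and here the invariant measure is the normalised lift of the Lebesgue measure. So the averages in~\eqref{eq:label} converge to $\rho$.
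\end{proof}

\begin{proposition}\label{prop:Chern}
We have $\omega_{t+q}=\omega_t$ and $p(t+q)=p(t)-m\cdot e$. In particular, $\Ch=\cB$.
\end{proposition}

\begin{proof}
Following the path $\theta-te$ for $0\le t\le1$ defines a homeomorphism of $\cG$, which permutes each fibre and commutes with $S$. The length of the cycle through a point is a continuous $S$-invariant function, hence a constant. This constant divides $q$, so $\omega_{t+q}=\omega_t$.

The winding number of $[0,q]\ni t\mapsto P(\omega_t)$ is a continuous function of the starting point in $\cG$. It is $S$-invariant by~\eqref{eq:cocycle}, hence constant. Its sum over the $q$ points of a fibre is the winding number of $[0,q]\ni t\mapsto u(\theta-te)$, which is $-q\,m\cdot e$.
\end{proof}

\section{Bulk-edge correspondence for dislocations}\label{sec:edge}

We fix an open gap $g$. Since~\eqref{eq:gap} is closed and translation invariant, for each $\mu\in g$ all the states of $\cG$ are gapped at chemical potential $\mu$, with a common gap. So Section~\ref{sec:facts} applies to them and to $\omega^-$, with constants which depend on $\mu$.

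For any state $\varphi$, let $\cE^{t,\mu}_{a,b}(\varphi)$ be the sum in~\eqref{eq:G} restricted to $a<x\le b$. By Lemma~\ref{lem:basic}(iii),
\begin{equation}\label{eq:lower}
\cE^{t,\mu}_{a,b}(\varphi)\ge-C\qquad\text{for all }\varphi,a,b,t.
\end{equation}
Together with a product trial state, this shows that $G$ is bounded. It is concave in $\mu$, as an infimum of affine functions.

Let $a<-\ell-R$ and $b>\ell+R$. By two applications of Lemma~\ref{lem:glue}, if $\varphi$ is $\delta$-close to $\omega^-$ on $W_a$ and to $\omega_t$ on $W_b$, then
\begin{equation}\label{eq:trial}
G(t,\mu)\le\cE^{t,\mu}_{a,b}(\varphi)+2\eps .
\end{equation}

\subsection{The edge charge}

Write $P(\omega^-)=\re^{2\ri\pi p^-}$.

\begin{proposition}\label{prop:charge}
For all $t\in\R$ and $\mu\in g$, we have $Q(t,\mu)\in p(t)-p^-+\Z$.
\end{proposition}

\begin{proof}
We drop $t$ from the notation. Let $\varphi$ be admissible. Its average over the gauge group is admissible and has the same energy, so we may assume that $\varphi$ is gauge invariant. Let
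\[
Y_L:=\sum_xf_L(x)\,(n_x-\omega^\pm(n_x)),
\]
with the sign convention of~\eqref{eq:G}. Under $\varphi$, each tail of the sequence $(n_x)$ has the same law as under $\omega^\pm$, and the finitely many remaining $n_x$ are integers. By Lemma~\ref{lem:pol}, $Y_L$ converges in $L^2(\varphi)$ to a variable $Y$ with values in $p-p^-+\Z$.

Fix $Q_0\in p-p^-+\Z$. We split $\varphi$ according to whether $Y\le Q_0$ or $Y\ge Q_0+1$. Let $\Pi_L^-$ be the spectral projector of $Y_L$ on $(-\infty,Q_0+\frac12)$, and $\Pi_L^+:=1-\Pi_L^-$. The vectors $\Pi_L^\pm\Omega_\varphi$ converge in the GNS space of $\varphi$. We define weights $w_\pm$ and states $\varphi_\pm$ by
\[
w_\pm\varphi_\pm(A):=\lim_{L\to\infty}\varphi(\Pi_L^\pm A\,\Pi_L^\pm),
\]
and we ignore a state of weight zero. A local gauge invariant observable commutes with $Y_L$ for large $L$. Since all the functionals are gauge invariant, we get $\varphi=w_-\varphi_-+w_+\varphi_+$. Moreover,
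\[
\lim_{L\to\infty}\varphi_-(Y_L)\le Q_0,\qquad \lim_{L\to\infty}\varphi_+(Y_L)\ge Q_0+1 .
\]

Let $\overline\cE_L^{\,\mu}$ be the average of $\cE^\mu_{-b-1,b}$ over $L\le b<2L$. By Lemma~\ref{lem:basic}(iv), both $\varphi_-$ and $\varphi_+$ approach $\omega^-$ on the left and $\omega^+$ on the right. So~\eqref{eq:trial} gives $\liminf_L\overline\cE_L^{\,\mu}(\varphi_\pm)\ge G(\mu)$ for all $\mu\in g$. By the definition of $f_L$,
\[
\overline\cE_L^{\,\mu}(\varphi_\pm)=\overline\cE_L^{\,\mu\pm s}(\varphi_\pm)\pm s\,\varphi_\pm(Y_L).
\]
We let $L\to\infty$, average with the weights $w_\pm$, and take the infimum over $\varphi$. For small $s>0$, we obtain
\[
G(\mu)\ge\min\big\{G(\mu-s)-sQ_0,\ \ G(\mu+s)+s(Q_0+1)\big\}.
\]
If $G$ were differentiable at $\mu$ with $Q_0<-G'(\mu)<Q_0+1$, both terms on the right would exceed $G(\mu)$ for small $s$. So $Q(\mu)\in p-p^-+\Z$ almost everywhere, and then everywhere by right continuity.
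\end{proof}

\subsection{Continuity in the dislocation parameter}\label{ssec:cont}

The continuity of $G$ in $t$ is delicate, because the edge may be covered by an arbitrarily thick layer of another phase, possibly gapless. A small change of $t$ could then change the energy of the layer by a large amount. Our remedy is to lengthen the layer until its far end sees almost the same medium as before.

\begin{proposition}\label{prop:cont}
For each $\mu\in g$, the function $t\mapsto G(t,\mu)$ is continuous.
\end{proposition}

\begin{proof}
We absorb $-\mu n_x$ into the interactions and drop $\mu$. Let $t_k\to t$. Write $\xi:=(\theta-te,\omega_t)$, and define $\xi_k$ likewise.

Let $\varphi$ be admissible at $t$, and fix $a$ and $b$ far enough. For large $k$, the state $\varphi$ is $\delta$-close to $\omega_{t_k}$ on $W_b$. So~\eqref{eq:trial} gives $\limsup G(t_k)\le\cE^t(\varphi)+2\eps$, and $G$ is upper semicontinuous.

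For the converse, let $\varphi_k$ be admissible at $t_k$, with $\cE^{t_k}(\varphi_k)\le G(t_k)+1/k$. We may assume that $G(t_k)$ converges and that $\varphi_k\to\varphi$. Fix $0<\eps<\frac12$, and the corresponding $R,\delta$.

\medskip

\noindent{\em Step 1: the phase of the layer.} Let $\cM$ be a minimal subset of the set of limit points of $S^x(\xi,\varphi)$ as $x\to+\infty$. Its points have the form $(\theta',\omega',\sigma)$, and it projects onto $\cG$. The total energy $\cE^{t_k}(\varphi_k)$ is bounded, so by~\eqref{eq:lower} all its partial sums are bounded uniformly in $k$. Passing to the limit, the function $(\sigma-\omega')(h_1^{\theta'})$ has bounded Birkhoff sums on $\cM$. It is therefore equal to $v\circ S-v$, with $v$ continuous.

For $R'\ge r$, consider the condition
\begin{equation}\label{eq:Markov}
\forall z>R',\qquad I_\sigma\big((-r,0]:(R',z]\,\big|\,(0,R']\big)\le\eps^2,\quad
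I_\sigma\big((0,r]:(-z,-R']\,\big|\,(-R',0]\big)\le\eps^2 .
\end{equation}
It is closed in $\sigma$. By~\eqref{eq:CMI} and its mirror image, each $\sigma$ satisfies it for some $R'$. By Baire's theorem, it holds with a single $R'$ on a nonempty open set $\cU\subset\cM$. We shrink $\cU$ so that $v$ varies by at most $\eps$ on $\cU$, and so that any two states $\sigma$ from $\cU$ are $\eps^2/2$-close on $[-R',R']$.

Let $\cU'\subset\cU$ be closed with nonempty interior. Finitely many translates of $\cU'$ cover $\cM$, so their closed projections cover $\cG$. Hence the projection of $\cU$ contains a nonempty open set $\cV\subset\cG$. Fix a point $(\xi_*,\sigma_*)\in\cU$ with $\xi_*\in\cV$. By the definition of $\cM$, there is $x>\ell+r$ such that
\[
S^x\xi\in\cV\qquad\text{and}\qquad\|S^x\varphi-\sigma_*\|_{[-R',R']}<\eps^2/2 .
\]
The same holds for $\xi_k$ and $\varphi_k$ if $k$ is large. We fix such a $k$, and we choose states $\sigma$ and $\sigma_k$ with $S^x(\xi,\sigma)\in\cU$ and $S^x(\xi_k,\sigma_k)\in\cU$. Both are $\eps^2$-close to $\varphi_k$ on $[x-R',x+R']$.

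\medskip

\noindent{\em Step 2: a trial state at $t$.} Choose $a<-\ell-R$ and $b>x+R$ such that $\varphi_k$ equals $\omega^-$ on $(-\infty,a+R]$ and $\omega_{t_k}$ on $[b-R,\infty)$. We apply Lemma~\ref{lem:markov} with
\[
\Lambda_0=(x-r,x],\quad\Lambda_1=(-\infty,x],\quad\Lambda_2=(x,x+R'],\quad\Lambda_3=(x+R',\infty).
\]
It gives a state $\psi_1$ equal to $\varphi_k$ on $(-\infty,x]$, equal to $\sigma$ on $(x,\infty)$, and $8\eps$-close to $\varphi_k$ on $(x-r,x+r]$.

Since $\cM$ is minimal, we can let $L\to+\infty$ along a sequence with $S^L(\xi,\sigma)\to(\xi_k,\sigma_k)$. Set $y:=x+L$. For large $L$ we have $S^y(\xi,\sigma)\in\cU$, and $S^{-L}\varphi_k$ is $2\eps^2$-close to $\psi_1$ on $[y-R',y+R']$. Now let
\[
\Lambda_0=(y,y+r],\quad\Lambda_1=(y,\infty),\quad\Lambda_2=(y-R',y],\quad\Lambda_3=[a-R,y-R'].
\]
The chain rule gives
\[
I_{\psi_1}(\Lambda_0:\Lambda_3\,|\,\Lambda_2)=I_\sigma\big(\Lambda_0:(x,y-R']\,\big|\,\Lambda_2\big)+I_{\psi_1}\big([a-R,x]:\Lambda_0\,\big|\,(x,y]\big).
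\]
The first term is at most $\eps^2$ by~\eqref{eq:Markov}. The second tends to $0$ by~\eqref{eq:CMI}, since $\psi_1$ does not depend on $L$. So Lemma~\ref{lem:markov} applies with $2\eps$ in place of $\eps$. It gives a state $\psi$ equal to $\psi_1$ on $[a-R,y]$, equal to $S^{-L}\varphi_k$ on $(y,\infty)$, and $14\eps$-close to $\sigma$ on $(y-r,y+r]$.

\medskip

\noindent{\em Step 3: its energy.} The state $\psi$ equals $\omega^-$ on $W_a$. Since $S^L\xi\to\xi_k$, it is $\delta$-close to $\omega_t$ on $W_{b+L}$ for large $L$. Only $2r$ terms straddle the cuts at $x$ and $y$. So~\eqref{eq:trial} gives, with $C$ independent of $\eps$, $k$ and $L$,
\[
G(t)\le\cE^t_{a,x}(\varphi_k)+\cE^t_{x,y}(\sigma)+\cE^t_{y,b+L}(S^{-L}\varphi_k)+C\eps .
\]
The second term equals $v(S^y(\xi,\sigma))-v(S^x(\xi,\sigma))$, which is at most $\eps$. The third tends to $\cE^{t_k}_{x,b}(\varphi_k)$ as $L\to\infty$. Hence
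\[
G(t)\le\cE^{t_k}(\varphi_k)+\big(\cE^t_{a,x}-\cE^{t_k}_{a,x}\big)(\varphi_k)+(C+1)\eps .
\]
The difference in the middle involves only the terms with index in $[-\ell,x]$, and $x$ does not depend on $k$. So it tends to $0$ as $k\to\infty$. We conclude that $G(t)\le\lim G(t_k)$.
\end{proof}

\subsection{The spectral flow}

\begin{proof}[Proof of Theorem~\ref{th:bec}]
The function $Q(t,\cdot)$ is nondecreasing and right continuous. By Proposition~\ref{prop:charge}, it is piecewise constant with integer jumps. These jumps are the values in $g$ of
\[
\lambda_k(t):=\inf\{\mu\in g:\ Q(t,\mu)\ge p(t)-p^-+k\},\qquad k\in\Z,
\]
where $\inf\emptyset:=\sup g$.

By Proposition~\ref{prop:cont} and concavity, $Q(t',\mu)\to Q(t,\mu)$ as $t'\to t$, for every $\mu$ which is not a jump of $Q(t,\cdot)$. For such $\mu$, the integer $Q(t',\mu)-p(t')+p^-$ is constant for $t'$ near $t$. These $\mu$ are dense in $g$, so $\lambda_k$ is continuous.

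By Proposition~\ref{prop:Chern}, $Q$ is $q$-periodic in $t$, while $p(t+q)=p(t)-m\cdot e$. Hence $\lambda_k(t+q)=\lambda_{k-m\cdot e}(t)$. Let $E\in g$, and $k_0:=Q(0,E)-p(0)+p^-$. Then $\lambda_k(0)\le E$ if and only if $k\le k_0$, and $\lambda_k(q)\le E$ if and only if $k\le k_0+m\cdot e$. The net number of levels which cross $E$ downwards is therefore $m\cdot e$. Together with Proposition~\ref{prop:Chern}, this proves the theorem.
\end{proof}

\subsection{An example with fractional indices}\label{ssec:example}

Let $0<\alpha<\frac12$ be irrational and let $q\ge1$. We consider spinless fermions and the orbitals
\[
w_j(x):=\phi\Big(x-\frac{j-\theta}\alpha\Big),\qquad \phi(s):=\cos(\pi s/2)\,\mathbf 1(|s|\le1),\qquad j\in\Z .
\]
They are normalised in $\ell^2(\Z)$, and have disjoint supports of at most two sites. Let $\pi_j$ be the occupation number of $w_j$, and $s_j:=\pi_{j+1}+\dots+\pi_{j+q}$. The interactions
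\[
h_x^\theta:=n_x+\sum_jw_j(x)^2\left[(s_j-1)^2-\pi_j\right]
\]
form a quasi-periodic family over $\TT^1$. Up to a constant, the formal Hamiltonian at chemical potential $\mu$ is
\[
\sum_j\Big[(s_j-1)^2-\frac\mu q(s_j-1)\Big]+(1-\mu)\Big(\sum_xn_x-\sum_j\pi_j\Big).
\]
Its terms commute, and the last factor counts the particles outside the orbitals $w_j$. For $|\mu|<1$, the $q$ states in which exactly every $q$-th orbital is filled are gapped ground states. The shift $\theta\to\theta+1$ permutes them cyclically. So $\cG$ is a connected covering with $q$ sheets, and $\rho=\alpha/q$. For $e=1$ all the indices equal $1/q$: a net number of one level crosses the gap $(-1,1)$ every $q$ periods of the dislocation.

\section{Proofs concerning gluing}\label{sec:proofs}

\subsection{Exchanging two half-lines}

We work with two copies of the chain. Let $\sw$ be the automorphism of $\cA\otimes\cA$ which swaps the copies at the sites $x\ge1$, and let $\fl$ be the one which swaps them at all sites. For a local unitary $U$ with $\fl(U)=U$, we define the {\em exchange} $\beta(A):=\sw(U^*AU)$ and its cost
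\[
D:=\sum_{z\le0}\big[\beta(h_z\otimes1)-h_z\otimes1\big]+\sum_{z>0}\big[\beta(h_z\otimes1)-1\otimes h_z\big].
\]
If $U$ is supported in $[-R+r,R-r]$, only the terms supported in $W_0$ contribute. In particular, $\|D\|\le2J(2R+1)$.

\begin{lemma}\label{lem:exchange}
For all $(h,\omega)\in\cX$ and $\eps>0$, there is such a unitary $U$ with $(\omega\otimes\omega)(D)<\eps/2$.
\end{lemma}

\begin{proof}
The algebra $\cA\otimes\cA$ acts irreducibly on $\cH\otimes\cH$. We write $\Omega_2:=\Omega\otimes\Omega$, $\HH:=H\otimes1+1\otimes H$ and $\mathbf h_z:=h_z\otimes1+1\otimes h_z$.

\medskip

\noindent{\em Step 1: $\sw$ is implemented by a unitary.} Let $\Sigma_y$ be the swap operator on $(0,y]$, and let $\rho_I$ denote the density matrix of $\omega$ on $I$. Then $\bra\Omega_2,\Sigma_y\Omega_2\ket=\Tr\rho_{(0,y]}^2$. By Lemma~\ref{lem:Hastings}, this does not tend to $0$. So $(\Sigma_y)$ has a nonzero self-adjoint weak limit point $\Sigma$, which satisfies $A\Sigma=\Sigma\,\sw(A)$ for all $A$. By irreducibility $\Sigma^2$ is a scalar, and we normalise $\Sigma$ so that $\Sigma^2=1$.

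The observable $B:=\sum_z(\sw(\mathbf h_z)-\mathbf h_z)$ is local, and $\sw(B)=-B$. The operators $\Sigma\HH\Sigma$ and $\HH+B$ both implement the dynamics of the interaction $(\sw(\mathbf h_z))$. So $\Sigma\HH\Sigma=\HH+B+c$ for some constant $c$. Conjugating once more by $\Sigma$ gives $c=0$. Hence $\Psi:=\Sigma\Omega_2$ is in the domain of $\HH$, and $\bra\Psi,\HH\Psi\ket=(\omega\otimes\omega)(B)$. Since $D+\fl(D)=B+\sw(U^*[\HH,U])$, we obtain
\begin{equation}\label{eq:cost}
2\,(\omega\otimes\omega)(D)=\bra U\Psi,\HH\,U\Psi\ket .
\end{equation}

\noindent{\em Step 2: a local unitary removes almost all the energy of $\Psi$.} Let $A$ be a bounded self-adjoint operator which preserves the domain of $\HH$, with $\dot A:=\ri[\HH,A]$ bounded. Then
\[
E(A):=\bra\re^{\ri A}\Psi,\HH\,\re^{\ri A}\Psi\ket=\bra\Psi,\HH\Psi\ket+\int_0^1\bra\re^{\ri sA}\Psi,\dot A\,\re^{\ri sA}\Psi\ket\,\rd s .
\]
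So $E$ is continuous under bounded strong convergence of the pair $(A,\dot A)$.

There is a self-adjoint $A_0$, vanishing on the orthogonal complement of $\{\Psi,\Omega_2\}$, with $\re^{\ri A_0}\Psi=\Omega_2$. It satisfies the conditions above, and $E(A_0)=0$. The flip of $\cH\otimes\cH$ commutes with $\Sigma$, so it fixes $\Omega_2$ and $\Psi$, and commutes with $A_0$. For real $\kappa\in C_c^\infty(\R)$, let
\[
A^\kappa:=\int\kappa(s)\,\re^{\ri s\HH}A\,\re^{-\ri s\HH}\,\rd s,\qquad\text{so that}\qquad \ri[\HH,A^\kappa]=-A^{\kappa'} .
\]
We approximate $A_0$ in three stages. First, $E(A_0^\kappa)\to0$ when $\kappa$ runs through an approximate identity, and we fix $\kappa$ with $E(A_0^\kappa)<\eps$. Second, by the Kaplansky density theorem, $A_0$ is the strong limit of a bounded sequence of self-adjoint $A_k\in\cA\otimes\cA$, which we make $\fl$-invariant by averaging. Then $E(A_k^\kappa)\to E(A_0^\kappa)$, and we fix $k$ with $E(A_k^\kappa)<\eps$. Third, $A_k^\kappa$ is in the domain of the generator of the dynamics, for which the local observables are a core. So there is a local $A$ with $E(A)<\eps$, which we may take self-adjoint and $\fl$-invariant. We set $U=\re^{\ri A}$ and conclude with~\eqref{eq:cost}.
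\end{proof}

For fixed $U$, the inequality $(\omega\otimes\omega)(D)<\eps/2$ is an open condition on $(h,\omega)$. Since $\cX$ is compact, finitely many unitaries suffice for all of $\cX$. We choose $R$ so that they are all supported in $[-R+r,R-r]$, and we set $\delta:=\eps/(8J(2R+1))$.

By translation, for each $(h,\omega)\in\cX$ and $x\in\Z$ we get an exchange $\beta_x$ at $x$, with cost $D_x$ supported in $W_x$. For any two states $\varphi,\varphi'$ which are $\delta$-close to $\omega$ on $W_x$,
\begin{equation}\label{eq:Dx}
(\varphi\otimes\varphi')(D_x)\le\eps/2+2\delta\|D_x\|\le\eps .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:glue}}

Set $\psi(A):=(\varphi\otimes\varphi')(\beta_x(A\otimes1))$. The exchange $\beta_x$ acts as the identity on $(-\infty,x-R+r)$ and as $\fl$ on $(x+R-r,\infty)$. So $\psi$ has the required restrictions. The sum to be estimated is $(\varphi\otimes\varphi')(D_x)$, and~\eqref{eq:Dx} applies. \qed

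\subsection{Proof of Lemma~\ref{lem:insert}}

In $\beta:=\beta_x\circ\beta_y$, the two swaps cancel to the right of $y$. So $\beta$ is the conjugation by a local unitary. Hence the state $\psi(A):=(\omega\otimes\varphi)(\beta(A\otimes1))$ has the form required in Lemma~\ref{lem:basic}(ii), with a finite part of the second copy as ancilla. It equals $\varphi$ on $(x+R,y-R)$.

We have $\beta=\beta_x$ on observables supported in $(-\infty,y-R+r)$, and $\beta=\fl\circ\beta_y$ on those supported in $(x+R-r,\infty)$. Therefore
\[
\sum_z(\psi-\omega)(h_z)=(\varphi-\omega)(H_{x,y})+(\omega\otimes\varphi)(D_x)+(\varphi\otimes\omega)(D_y).
\]
The result follows from Lemma~\ref{lem:basic}(ii) and~\eqref{eq:Dx}. \qed

\subsection{Proof of Lemma~\ref{lem:markov}}

By weak-$*$ compactness, we may assume that $\Lambda_3$ is finite. It is enough to define the state on $\Lambda_1\cup\Lambda_2\cup\Lambda_3$.

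We first correct $\varphi$ so that it agrees exactly with $\sigma$ on $\Lambda_2$, with a device from~\cite{DR09}. Let $\rho$ and $\varsigma$ be the density matrices of $\varphi$ and $\sigma$ on $\Lambda_2$. Let $\Delta:=(\rho-\varsigma)_+$ and $K:=\varsigma^{1/2}(\varsigma+\Delta)^{-1/2}$, with the inverse taken on the support. Then $\|K\|\le1$. Since $\rho\le\varsigma+\Delta$, we have $K\rho K^*\le\varsigma$ and
\[
\Tr\big[\rho\,(1-\operatorname{Re}K)\big]\le\Tr(\varsigma+\Delta)-\Tr\big[\varsigma^{1/2}(\varsigma+\Delta)^{1/2}\big]\le\Tr\Delta\le\eps^2/2 .
\]
So $\varphi((1-K)^*(1-K))\le\eps^2$, and $\|\varphi(K^*\cdot K)-\varphi\|\le2\eps$. Let $w:=1-\varphi(K^*K)\le2\eps$. For $A_1\in\cA_{\Lambda_1}$ and $A_2\in\cA_{\Lambda_2}$, we define
\[
\varphi'(A_1A_2):=\varphi(A_1K^*A_2K)+w^{-1}\,\varphi\big(A_1(1-K^*K)\big)\Tr\big[(\varsigma-K\rho K^*)A_2\big],
\]
omitting the last term if $w=0$. This is a state on $\Lambda_1\cup\Lambda_2$. It equals $\varphi$ on $\Lambda_1$ and $\sigma$ on $\Lambda_2$, and it is $4\eps$-close to $\varphi$. So it is $5\eps$-close to $\sigma$ on $\Lambda_0\cup\Lambda_2$.

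We now use the recovery theorem of Fawzi and Renner~\cite{FR15}, in the form proved in~\cite{JRSWW18}. It provides a quantum channel $\cR$ from $\Lambda_2$ to $\Lambda_2\cup\Lambda_3$ such that
\[
\cR(\sigma|_{\Lambda_2})=\sigma|_{\Lambda_2\cup\Lambda_3},\qquad
\big\|({\rm id}\otimes\cR)(\sigma|_{\Lambda_0\cup\Lambda_2})-\sigma\big\|_{\Lambda_0\cup\Lambda_2\cup\Lambda_3}\le2\,I_\sigma(\Lambda_0:\Lambda_3\,|\,\Lambda_2)^{1/2}.
\]
Channels are contractions, so $({\rm id}\otimes\cR)(\varphi')$ has the required properties. \qed

\appendix

\section{Hastings' bound in infinite volume}\label{app:Hastings}

The next lemma is a weak form of the area law. Its proof follows Hastings~\cite{Has07}. We include it because we need the statement under the sole assumption~\eqref{eq:gap}, without translation invariance.

\begin{lemma}\label{lem:Hastings}
Let $(h,\omega)\in\cX$, and let $\rho_I$ be the density matrix of $\omega$ on $I$. Then $\Tr\rho^2_{(0,y]}$ does not tend to $0$ as $y\to\infty$.
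\end{lemma}

\begin{proof}
Assume the contrary. Then $\|\rho_{(x,y]}\|\le d^x\|\rho_{(0,y]}\|\to0$ for each fixed $x\ge0$. The constants $C,c>0$ below depend only on $d,r,J,\gamma$.

Write $A(s):=\re^{\ri sH}A\re^{-\ri sH}$. We use the Lieb--Robinson bound in the following form~\cite{NSY19}. If $A\in\cA_\Lambda$, then $A(s)$ differs from its tracial conditional expectation on the $l$-neighbourhood of $\Lambda$ by at most $C|\Lambda|\,\|A\|\,\re^{C|s|-l}$.

Let $L$ be a large power of $2$, and let $\kappa$ be the centred Gaussian density of variance $L$. With $P_\Omega:=|\Omega\ket\bra\Omega|$, the gap gives
\begin{equation}\label{eq:filter}
\Big\|\int\kappa(s)\,\re^{\ri sH}\rd s-P_\Omega\Big\|\le\re^{-cL}.
\end{equation}
In all integrals against $\kappa$ below, the range $|s|>cL$ contributes at most $C\re^{-c'L}$.

\medskip

\noindent{\em Step 1: splitting the Hamiltonian.} The commutator $[H,H_{a,b}]$ has norm at most $C$, and is supported within $2r$ of $\{a,b\}$. In particular $\|(H_{a,b}-\omega(H_{a,b}))\Omega\|\le C$. We also have
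\[
\int\kappa(s)H_{a,b}(s)\,\rd s=H_{a,b}+\int\kappa(s)\int_0^s\ri[H,H_{a,b}](s')\,\rd s'\,\rd s .
\]
We localise the last term and use~\eqref{eq:filter}. This gives a self-adjoint $K_{a,b}$ of norm at most $CL$, supported within $L/8$ of $\{a,b\}$, such that
\[
M_{a,b}:=H_{a,b}+K_{a,b}-\omega(H_{a,b})\qquad\text{satisfies}\qquad\|M_{a,b}\Omega\|\le C\re^{-cL}.
\]
Let $I=(x,y]$ with $y-x>4L$, and set
\[
M_{\rm in}:=M_{x+L/4,\,y-L/4},\qquad M_{\rm out}:=H-M_{x-L/4,\,y+L/4},\qquad B:=H-M_{\rm in}-M_{\rm out}.
\]
Then $M_{\rm in}\in\cA_I$. The group $\re^{\ri sM_{\rm out}}$ commutes with $\cA_I$, since it implements an interaction with no term meeting $I$. The observable $B$ has norm at most $CL$, and is supported within $L/2$ of $\{x,y\}$.

\medskip

\noindent{\em Step 2: a local test.} Let $W:=(x-L,x+L]\cup(y-L,y+L]$. The unitary $u_s:=\re^{\ri sH}\re^{-\ri s(H-B)}$ solves $\partial_su_s=\ri B(s)u_s$. Replacing $B(s)$ by its conditional expectation on $W$, we get unitaries $\tilde u_s\in\cA_W$ with $\|u_s-\tilde u_s\|\le C\re^{-cL}$ for $|s|\le cL$. Let $O:=\int\kappa(s)\tilde u_s\,\rd s$, so that $\|O\|\le1$.

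Write $\cH=\cH_I\otimes\cH'$, and let $\rho'$ be the reduced density matrix of $\Omega$ on $\cH'$. Let $\varrho$ be either $P_\Omega$ or $\rho_I\otimes\rho'$. Both have the same marginals, so in Hilbert--Schmidt norm
\[
\big\|(\re^{-\ri s(M_{\rm in}+M_{\rm out})}-1)\varrho^{1/2}\big\|_2\le|s|\big(\|M_{\rm in}\Omega\|+\|M_{\rm out}\Omega\|\big).
\]
With~\eqref{eq:filter}, this gives $\|(O-P_\Omega)\varrho^{1/2}\|_2\le C\re^{-cL}$. Hence
\[
\omega(O^*O)\ge\tfrac12,\qquad\Tr\big[(\rho_I\otimes\rho')\,O^*O\big]\le2\|\rho_I\|+C\re^{-cL}.
\]

\noindent{\em Step 3: entropy.} Fix $L$ and $x\ge0$, and let $y\to\infty$, so that $\|\rho_I\|\to0$. Relative entropy decreases under the measurement $\{O^*O,1-O^*O\}$. So $I_\omega(W\cap I:W\setminus I)\ge cL-C$ for large $y$.

By the proof of Lemma~\ref{lem:basic}(iv), the two components of $W$ become independent as $y\to\infty$. So this mutual information equals $\iota(x)+\iota(y)+o(1)$, where $\iota(z):=I_\omega((z-L,z]:(z,z+L])$. Since $x$ is arbitrary, $\liminf_{z\to\infty}\iota(z)\ge(cL-C)/2$.

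Let $s_L:=L^{-1}\limsup_{z\to\infty}\Ent((z,z+L])$. We have shown that $s_{2L}\le s_L-c/8$ for all large powers of $2$. This is impossible, since $0\le s_L\le\log d$.
\end{proof}

\section{Lattice fermions}\label{app:fermions}

Consider fermions with finitely many modes per site, and a finite range interaction which conserves the particle number. Let $\omega$ satisfy~\eqref{eq:gap} on the CAR algebra. The argument of~\eqref{eq:var} shows that $\omega$ is gauge invariant, hence even. The Jordan--Wigner transformation identifies the even local observables with those of a spin chain. It maps $h$ to a finite range interaction and $\omega$ to an even state. We check that this state satisfies~\eqref{eq:gap} with the same $\gamma$, so that all our results apply to it.

The inequality holds for even $A$, and the cross terms between even and odd parts vanish. Let $A$ be an odd local spin observable, and let $V:=\exp\big(\ri\pi\sum_{x\le0}(1-f_L(x))n_x\big)$. This formal product is a Jordan--Wigner string which is slowly switched off. For large $L$, the products $AV$ and $AV^*$ are local odd fermionic observables. We apply~\eqref{eq:gap} to both and take the average. The estimate~\eqref{eq:twist} also holds for this $V$, so
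\[
\omega(A^*[H,A])+C\|A\|^2/L\ge\gamma\,\omega(A^*A).
\]
It remains to let $L\to\infty$.

\end{document}
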